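\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}

\title{A Higman embedding theorem with linear conjugator length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed every finitely generated recursively presented group in a finitely presented group whose conjugator length function is linear, and whose annular Dehn function is therefore equivalent to its Dehn function. The embedding creates no new conjugacies, and the word problem of the larger group is Turing equivalent to the conjugacy problem of the smaller. This strengthens the embedding theorem of Ol'shanskii and Sapir. We also show that a group with conjugacy problem in NP need not embed in any finitely presented group with polynomial annular Dehn function.

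\smallskip
\noindent\textbf{2020 Mathematics Subject Classification: 20F65, 20F10, 20E06}

\noindent\emph{Key words and phrases:} conjugacy problem, conjugator length, annular Dehn function, Higman embedding
\end{abstract}

\maketitle

\section{Introduction}

To demonstrate that words $u$ and $v$ are conjugate in a finitely presented group, one must produce a word $w$ with $wuw^{-1}=v$, and one must derive this equation from the defining relations. Two functions record the cost over all conjugate pairs with $|u|+|v|\le n$. The \emph{conjugator length function} $\CL(n)$ is the least bound on the length of a shortest $w$. The \emph{annular Dehn function} $\Ann(n)$ is the least bound on the number of conjugates of relators needed to express $wuw^{-1}v^{-1}$, for the best choice of $w$. Restricting to empty $v$ gives the \emph{Dehn function} $\Area(n)$.

Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$ and all $n$, and write $f\simeq g$ if $f\preceq g\preceq f$. We call $f$ \emph{linear} if $f\simeq n$. The three functions are related as follows.

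\begin{thm}[Brick and Corson \cite{BC}]\label{BC}
In a finitely presented group, $\CL\preceq\Ann$ and $\Area(n)\le\Ann(n)\le\Area(2\CL(n)+n)$.
\end{thm}

So when $\CL$ is linear, $\Ann\simeq\Area$, and the conjugacy problem reduces to the word problem by a search through short words. In general the situation is much worse. Gillis and Riley \cite{GR} showed that no two of the three functions determine the third. Gillis and Wagner \cite{GW1,GW2} realized a wide range of pairs $(\Area,\CL)$, and constructed a finitely presented group with quadratic conjugator length and unsolvable word problem. The conjugator length functions of finitely generated groups were classified in \cite{GMO,Van}. The survey \cite{BRS} describes the subject.

We ask how small these functions can be made by passing to a larger group. For the Dehn function the answers are classical. Higman \cite{Hig} proved that every finitely generated recursively presented group embeds in a finitely presented group, and Clapham \cite{Cla} showed that solvability of the word problem can be preserved. Birget, Ol'shanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group has word problem in NP if and only if it embeds in a finitely presented group with polynomial Dehn function.

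Solvability of the conjugacy problem does not pass to subgroups \cite{CM}, but it does pass to \emph{Frattini embedded} subgroups. These are the subgroups $G\le H$ such that elements of $G$ that are conjugate in $H$ are conjugate in $G$. Answering a question of Collins, Ol'shanskii and Sapir \cite{OS1} proved that every finitely generated group with solvable conjugacy problem Frattini embeds in a finitely presented group with solvable conjugacy problem. They also preserved Turing degrees. Their theorem says that the conjugator length of the larger group can be made recursive. Our main result is that it can be made linear.

\begin{thm}\label{main}
Every finitely generated recursively presented group $G$ embeds in a finitely presented group $H$ such that
\begin{enumerate}
\item $\CL_H(n)\simeq n$, and so $\Ann_H\simeq\Area_H$;
\item $G$ is Frattini embedded in $H$;
\item the word problem of $H$, the conjugacy problem of $H$, and the conjugacy problem of $G$ are Turing equivalent.
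\end{enumerate}
If $\CL_G$ is linear, then $G$ can also be made undistorted in $H$.
\end{thm}

In view of \cite{BORS}, one might expect $\Ann_H$ to be controlled by the complexity of the conjugacy problem of $G$, and one might expect an undistorted embedding in every case. (Sapir \cite{Sap} remarks that the embedding of \cite{OS1} comes with no control of complexity.) Both expectations fail.

\begin{thm}\label{negative}
For every recursive function $f$ there is a finitely generated group $G$, with word problem in $\mathrm{P}$ and conjugacy problem in $\mathrm{NP}$, such that
\begin{enumerate}
\item no finitely presented group $H$ containing $G$ has $\Ann_H\preceq f$;
\item $G$ is distorted in every finitely generated group that contains it and has linear conjugator length.
\end{enumerate}
\end{thm}

So the theorem of \cite{BORS} does not carry over to the conjugacy problem and the annular Dehn function. Take $f(n)=2^n$. Then $G$ embeds in a finitely presented group with polynomial Dehn function by \cite{BORS}, and in one with linear conjugator length by Theorem~\ref{main}, but in none that has both. The obstruction is that a conjugator from $u$ to $v$ must also carry each $u^k$ to $v^k$. Powers likewise underlie the examples of Macintyre (see \cite{OS2}) and Darbinyan \cite{Dar} of groups with solvable word problem that embed in no group with solvable conjugacy problem.

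Theorem~\ref{main} has these consequences.

\begin{cor}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has solvable conjugacy problem.
\item $G$ Frattini embeds in a finitely presented group with solvable word problem and linear conjugator length.
\item $G$ Frattini embeds in a finitely presented group whose annular Dehn function has a recursive upper bound.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{main} gives (1)$\Rightarrow$(2), and Theorem~\ref{BC} gives (2)$\Rightarrow$(3). In (3), Theorem~\ref{BC} bounds both $\CL$ and $\Area$ recursively. So the larger group has solvable conjugacy problem, and hence so does $G$.
\end{proof}

\begin{cor}
There is a finitely presented group with linear conjugator length that contains every finitely generated recursively presented group.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to Higman's universal finitely presented group \cite{Hig}.
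\end{proof}

Our group $H$ comes from Higman's ``rope trick,'' applied to a hyperbolic group $\G$ obtained from the Rips construction \cite{Rips}. We use no $S$-machines directly, and we do not use \cite{OS1}; we do quote the main theorem of \cite{BORS}. There are two difficulties.

The first is that the usual rope trick brings simultaneous conjugacy in $G$ into the conjugacy problem of $H$. We prevent this by making the relevant edge group malnormal modulo a subgroup that $G$ does not see. (For malnormal Higman embeddings by other methods, see Wagner \cite{Wag}.)

The second is that the construction has long conjugators of its own. They lie in the kernel $N$ of the Rips construction. As in Bridson's analysis of fibre products \cite{Bri}, they are governed by the cyclic subgroups of $Q=\G/N$. Although they are long, they are the outputs of short programs. So we put a copy of $N$ into the group that we are embedding, in such a way that these programs become words, and we identify the copy with the original. The use of small cancellation words to prescribe lengths goes back to Ol'shanskii \cite{Ol}. To avoid circularity we choose a single $Q$ that serves for every $G$, and we shorten an element of $N$ only as far as its shadow in $Q$ allows.

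\emph{The structure of this article.} Section~\ref{prelim} concerns lengths on graphs of groups, hyperbolic groups, and programs. In Section~\ref{construction} we construct $H$ and prove Theorem~\ref{main}, deferring three propositions. These are proved in Sections~\ref{secQ}, \ref{secB} and \ref{secCL}. Section~\ref{secneg} proves Theorem~\ref{negative}; it depends only on the construction in Section~\ref{defB} and on Section~\ref{secB}.

\section{Preliminaries}\label{prelim}

\subsection{Lengths and graphs of groups}
A \emph{length} on a group is a symmetric subadditive function $|\cdot|$ to $\N$ that vanishes only at $1$. A direct product is given the maximum of the lengths of its factors. We write $\FF(X)$ for the free group on $X$.

For numbers, $x\lesssim y$ means $x\le Cy+C$, where $C$ depends on the groups under discussion but not on their elements. When the given elements in a statement have total length $n$, we call an element \emph{small} if its length is $\lesssim n$. A group with a length has \emph{linear conjugator length} if any two conjugate elements have a small conjugator.

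Consider a finite graph of groups with a chosen spanning tree. Suppose that each vertex group has a length, and that the two lengths induced on each edge group agree. The fundamental group is generated by the vertex groups and the stable letters. Define the length of an element to be the least weight of a factorization, where an element of a vertex group weighs its length and a stable letter weighs $1$.

A \emph{path} is an expression $a_0\ep_1a_1\cdots\ep_ka_k$, where $\ep_1\cdots\ep_k$ is an edge path in the graph and the \emph{syllables} $a_j$ lie in the vertex groups along it. It represents a group element when we read tree edges as $1$ and the other edges as stable letters. It is \emph{reduced} if it contains no \emph{pinch} $\ep a\ep^{-1}$ with $a$ in the edge group of $\ep$. We call an element \emph{elliptic} or \emph{loxodromic} according to its action on the Bass--Serre tree \cite{Ser}.

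\begin{lemma}\label{trees}
In this setting the following hold.
\begin{enumerate}
\item Between any two prescribed vertices, each element $h$ is represented by a reduced path of weight $|h|$. In particular, the vertex groups embed isometrically.
\item A small element conjugates $h$ either into a vertex group or to a cyclically reduced closed path $\ep_1a_1\cdots\ep_ka_k$ with $k\ge1$ and $k+\sum|a_j|\lesssim|h|$.
\item Two cyclically reduced closed paths represent conjugate elements if and only if, after a cyclic permutation, they have the forms $\ep_1a_1\cdots\ep_ka_k$ and $\ep_1a'_1\cdots\ep_ka'_k$, and there are $p_j$ in the edge group of $\ep_j$ with
\begin{equation}\label{collins}
p_ja_j=a'_jp_{j+1}\qquad(j \bmod k).
\end{equation}
Any solution makes $p_1$ a conjugator between these two paths.
\item Suppose $u$ and $v$ are conjugate elements of vertex groups. Then either they are conjugate in a vertex group, or there is a \emph{chain} $u,x_1,\dots,x_m,v$, in which the $x_j$ lie in edge groups and consecutive terms are conjugate in a vertex group.
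\end{enumerate}
\end{lemma}

\begin{proof}
A factorization becomes a path of the same weight when we insert tree edges and trivial syllables. Removing a pinch does not increase weight, because the two lengths on the edge group agree. This gives (1). For (2), remove pinches cyclically; the conjugator is an initial part of the path. We have $k\lesssim|h|$ because, in a reduced path, a run of tree edges separated by trivial syllables has bounded length. Parts (3) and (4) are the standard conjugacy criteria; see \cite[Chapter IV.2]{LS} and \cite{Ser}.
\end{proof}

In particular, a free product of two groups with linear conjugator length has linear conjugator length. Removing pinches also solves the word problem, and membership in the vertex groups, provided that we can solve the word problems of the vertex groups, decide membership in the edge groups, and compute the edge identifications. This remains true relative to an oracle.

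\subsection{Hyperbolic groups}
We use standard facts from \cite[Chapters III.H and III.$\G$]{BH}. In this subsection all lengths are word lengths, and elements are written as geodesic words.

\begin{lemma}\label{axis}
In a torsion-free hyperbolic group, each $w\ne1$ can be written as $yw_0y^{-1}$ so that the paths labelled $yw_0^ky^{-1}$, for $k\ne0$, are quasi-geodesics with constants independent of $w$ and $k$. In particular, $k\lesssim|w^k|$ and $|w^j|\lesssim|w^k|$ for $0\le j\le k$.
\end{lemma}

\begin{proof}
Take $w_0$ shortest in the conjugacy class, and subject to this take $y$ shortest. The line through $y$ labelled by the powers of $w_0$ is a $|w_0|$-local geodesic. Only finitely many $w_0$ are too short for the local-to-global principle, so these lines are uniform quasi-geodesics. The path $y$ is a shortest route from $1$ to the line, so the claim holds once $|k||w_0|$ exceeds a constant.

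For the finitely many remaining pairs $(w_0,k)$, suppose the path $y$ fellow-travelled its $w^k$-translate for a long distance. Then two of its vertices $x$ would give the same value of $x^{-1}w^kx$. Since $w$ and $w^k$ have the same centralizer, cutting out the part between them would shorten $y$.
\end{proof}

We call this line the \emph{axis} of $w$. Recall that $F\le\G$ is \emph{malnormal} if $F\cap\g F\g^{-1}=1$ for all $\g\notin F$.

\begin{lemma}[Rips construction]\label{rips}
Let $Q$ have a finite presentation with generating set $Y$. There is a torsion-free hyperbolic group $\G$, generated by $Y\cup\{\mathtt n_1,\mathtt n_2\}$, in which $N=\langle\mathtt n_1,\mathtt n_2\rangle$ is normal and $\G/N=Q$. Moreover $Y$ freely generates a malnormal quasiconvex subgroup of $\G$.
\end{lemma}

\begin{proof}
Following \cite{Rips}, take relators $rw$, for $r$ a relator of $Q$, and $y^{\pm1}\mathtt n_iy^{\mp1}w$, for $y\in Y$. Here the $w$ are distinct long words in $\mathtt n_1,\mathtt n_2$. Choose them so that the presentation is $C'(1/6)$, no relator is a proper power, and every subword in the letters $Y^{\pm1}$ of a cyclic relator has less than a sixth of its length. Only the last assertion of the lemma needs comment.

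Consider a reduced diagram between a reduced $Y$-word and a geodesic. By Strebel's classification of bigons \cite{Str}, each face has at most two interior arcs and one arc on each side. These account for less than $\frac26+\frac16+\frac12$ of its perimeter, so there are no faces. Hence $\FF(Y)$ embeds as a convex subgroup.

The double $\G*_{\FF(Y)}\G'$ also has a $C'(1/6)$ presentation, since the new pieces are $Y$-words. So it contains no $\Z^2$. Suppose $1\ne f\in\FF(Y)\cap\g\FF(Y)\g^{-1}$ with $\g\notin\FF(Y)$, and let $\g'$ be the copy of $\g$. Then $f$ and the loxodromic element $\g\g'^{-1}$ generate $\Z^2$, a contradiction.
\end{proof}

Every free factor of $\FF(Y)$ is then also malnormal and quasiconvex in $\G$. We need one further result, a special case of \cite[Theorem 1.1]{BORS}.

\begin{thm}\label{bors}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
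\end{thm}

\subsection{Scripts}\label{scripts}
Fix a finitely generated group and a list $\phi_1,\phi_2,\dots$ of partial functions from tuples of words to words. A \emph{script} is a finite string of items. Each item is a generator, an expression $\phi_i(\xi_1,\dots,\xi_m)$ in which the $\xi_j$ are scripts, or the inverse of one of these. A generator costs $1$. An expression costs $i+m$ plus the costs of the $\xi_j$. The cost of a script is the sum of the costs of its items.

Evaluating a script gives a word, provided that every function application is defined. Let $\kappa(g)$ be the least cost of a script whose value represents $g$. This is a length, a form of Kolmogorov complexity, and it is at most the word length. A script of cost $n$ can be encoded by a binary word of length at least $n$ and $\lesssim n$, which can be padded to be longer if we wish.

\section{Proof of Theorem~\ref{main}}\label{construction}

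Throughout, $X$ is the $14$-letter alphabet consisting of $\mathtt a,\mathtt b,\mathtt c_1,\dots,\mathtt c_5$ and primed copies of these.

\subsection{The groups $Q$ and $\G$}
These do not depend on $G$. We prove the following in Section~\ref{secQ}.

\begin{prop}\label{propQ}
There is a torsion-free finitely presented group $Q$, with generating set $Y$ and solvable word problem, that has these properties.
\begin{enumerate}
\item For $1\ne x\in Q$ and $0\le j\le k$, we have $k\lesssim|x^k|$ and $|x^j|\lesssim|x|+|x^k|$.
\item For every recursively presented quotient $B$ of $\FF(X)$, there are a free factor $F$ of $\FF(Y)$ and a homomorphism $\theta:F\to\FF(X)$ as follows. The image $A$ of $F$ in $Q$ is undistorted, and if $R=\ker(F\to Q)$, then $\theta(R)$ normally generates $\ker(\FF(X)\to B)$.
\end{enumerate}
\end{prop}

Let $\G$ and $N$ come from applying Lemma~\ref{rips} to $Q$, and write $\bar\g$ for the image of $\g\in\G$ in $Q$. The length on $Q$ is always the word length. Let $\delta$ be an integer such that geodesic triangles in $\G$ are $\delta$-slim. We define a length on $\G$ from two ingredients.

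First, let $\kappa$ be the script length given by an effective list of all the functions that are primitive recursive relative to the word problem of $Q$. Second, let $\rho(\g)$ be the diameter of the image in $Q$ of the set of vertices on geodesics from $1$ to $\g$. Then $\rho$ is symmetric, it lies between $|\bar\g|$ and the word length of $\g$, and $\rho(\g\g')\le\rho(\g)+\rho(\g')+2\delta$. So
$$\ell(\g)=\kappa(\g)+\rho(\g)+2\delta\quad(\g\neq1),\qquad\ell(1)=0$$
is a length on $\G$. It is computable, since all the functions on our list are total and only finitely many scripts have a given cost.

\subsection{The group $B$}\label{defB}
Let $P$ be a group with a length. A \emph{naming} of $P$ is a set $\Sigma$ of non-empty positive words in $\mathtt a,\mathtt b$, called \emph{names}, together with a map $\nu:\Sigma\to P$. We require that $|\nu(\sigma)|\le|\sigma|$, and that each $x\in P$ be a product of elements $\nu(\sigma_j)^{\pm1}$ with $\sum|\sigma_j|\lesssim|x|$.

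Let $L=\FF(\mathtt a,\mathtt b,\mathtt c_1,\dots,\mathtt c_5)$, with its word length, and let $L'$ be its primed copy. Let $E\le L$ be generated by the words
$$W_\sigma=\sigma\mathtt c_1\sigma\mathtt c_2\sigma\mathtt c_3\sigma\mathtt c_4\sigma\mathtt c_5\sigma\qquad(\sigma\in\Sigma).$$
In a reduced product of these words and their inverses, the part of each factor from $\mathtt c_1$ to $\mathtt c_5$ survives cancellation. So $E$ is free on the $W_\sigma$, and $W_\sigma\mapsto\nu(\sigma)$ defines a $1$-Lipschitz homomorphism $\nu:E\to P$. Put
$$B(P)=L*_E(E\times P)*_EL',$$
where $e\in E\le L$ is identified with $(e,1)$, and its copy $e'\in L'$ with $(e,\nu(e))$. Both edge maps are isometric, so Lemma~\ref{trees} applies. We identify $P$ with $1\times P$. The following is proved in Section~\ref{secB}.

\begin{prop}\label{propB}
Let $B=B(P)$.
\begin{enumerate}
\item $X$ generates $B$, and the word length is bi-Lipschitz equivalent to the length of $B$. If $\Sigma$ and the relations among the $\nu(\sigma)$ are recursively enumerable, then $B$ is recursively presented.
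\item Any element of $B$ that conjugates a non-trivial element of $P$ into $E\times P$ lies in $E\times P$. In particular, $P$ is Frattini embedded.
\item The word problem of $B$, and membership in $P$, reduce in polynomial time to membership in $\Sigma$ and the word problem of $P$ for words in the names.
\item Any two conjugate elements of $B$ are joined by a bounded number of moves between small elements. Each move either conjugates by a small element, or replaces $(e,x)\in E\times P$ by $(e,x')$, where $x'$ is conjugate to $x$ in $P$. So if $P$ has linear conjugator length, then so does $B$.
\end{enumerate}
\end{prop}

Now let $G$ be the group of Theorem~\ref{main}. There is a partial recursive function $\phi_1$ that is defined exactly on the pairs of conjugate words of $G$, and that returns a conjugator. Give $G$ the script length for this one function. Then $G$ has linear conjugator length by construction. If $\CL_G$ is already linear, we use no function, so that the script length is the word length.

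Give $N$ the length $\ell$, and put $P=G*N$. We use two kinds of names, distinguished by their first letter:
\begin{itemize}
\item codes of scripts for $G$ that have a value;
\item padded codes $\sigma$ of scripts for $\G$ whose value $s$ lies in $N$ and satisfies $\ell(s)\le|\sigma|$.
\end{itemize}
Let $\nu$ send each name to its value. Every element $x$ of $G$ or $N$ has a name of length $\lesssim|x|$, so this is a naming. The set $\Sigma$ is recursively enumerable, and it is decidable relative to the conjugacy problem of $G$. From now on $B=B(G*N)$. It is a recursively presented quotient of $\FF(X)$.

\subsection{The group $M$}\label{defM}
Take $F$, $\theta$, $A$ and $R$ from Proposition~\ref{propQ}(2) for this $B$. Then $F$ is a malnormal quasiconvex subgroup of $\G$, and $F\cap N=R$. Take four copies of $\G$, and amalgamate them along identity maps:
$$M=\G_1*_N\G_2*_F\G_3*_N\G_4.$$
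This group is finitely presented. Call its two edge groups of type $N$ by the names $N_1$ and $N_2$. Write $f_i$ and $F_i$ for the copies of $f\in F$ and of $F$ in $\G_i$. All the copies of $R$ coincide in $M$. Put $D=\langle F_1,F_4\rangle$.

The \emph{fold} $M\to\G$ is the homomorphism that is the identity on each $\G_i$. We use it to identify $N_1$, $N_2$ and $R$ with subgroups of $N$. A second homomorphism $\lambda:M\to Q*Q$ maps $\G_1$ and $\G_4$ onto the two factors and kills $\G_2$ and $\G_3$.

The subgroup $R$ is normal in $D$. The quotient $D/R$ is generated by two copies of $A$, and $\lambda$ maps it onto $A*A$. So $\lambda$ induces an isomorphism $D/R\cong A*A$. As $A$ is undistorted in $Q$,
\begin{equation}\label{lift}
\text{each $d\in D$ lies in $qR$ for some $q\in D$ of word length $\lesssim|\lambda(d)|$.}
\end{equation}
Define $\pi:D\to B$ by $\pi(f_1)=\theta(f)$ and $\pi(f_4)=1$. This is well defined, and it factors through $\lambda$, because $\theta(R)$ is trivial in $B$. By \eqref{lift} there is an integer $K$ with $|\pi(d)|\le K|\lambda(d)|$ for all $d\in D$. From now on, the length on $\G$ is
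$$|\g|=\ell(\g)+K|\bar\g|.$$
It is $\lesssim\ell(\g)$, and it equals $\ell$ on $N$. Give $M$ the resulting length. The fold is $1$-Lipschitz and $K|\lambda(m)|\le|m|$ for all $m\in M$. So $\pi$ is $1$-Lipschitz for the length that $D$ inherits from $M$.

\subsection{The group $H$}
Let $H$ be the fundamental group of the following graph of groups. The vertex groups are $M$, a copy $M'$ of it, and $V=D\times B$. There are six edges.
\begin{itemize}
\item One \emph{$D$-edge} identifies $d\in D\le M$ with $(d,1)\in V$.
\item A second \emph{$D$-edge} identifies the copy $d'\in M'$ with $(d,\pi(d))\in V$.
\item Four \emph{$N$-edges} identify $N_1$, $N_2$ and their copies in $M'$ with $1\times N\le V$.
\end{itemize}
The $D$-edges form the spanning tree. All the edge maps are isometric, so $H$ acquires a length and Lemma~\ref{trees} applies. We embed $G$ as $1\times G\le V$.

\begin{lemma}\label{fp}
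$H$ is finitely presented, and its length is bi-Lipschitz equivalent to its word length.
\end{lemma}

\begin{proof}
To finite presentations of $M$ and $M'$, add the generators $X$ and the four stable letters. Then add these finitely many relations:
\begin{itemize}
\item $X$ commutes with the generators of $F_1$ and $F_4$;
\item $f'_1=f_1\theta(f)$ and $f'_4=f_4$ for all $f$ in a basis of $F$;
\item the stable letters conjugate the generators $\mathtt n_1,\mathtt n_2$ of each edge group to words in $X$ that represent them in $B$.
\end{itemize}
In the resulting group, $f'_1=f_1\theta(f)$ and $f'_4=f_4$ hold for all $f\in F$. For $r\in R$ we have $r_1=r_4$ and $r'_1=r'_4$, and so $\theta(r)=1$. Therefore all the relations of $B$ hold. The relations of $V$ and the edge relations follow, so this is a presentation of $H$.

For the second claim, it suffices to show that each element of $B$, or of a copy of $\G$, has word length in $H$ that is $\lesssim$ its length. For $B$ this is Proposition~\ref{propB}(1). Given $\g\in\G_i$, write $\g=\g_0s$, where $\g_0$ has word length $|\bar\g|$ and $s\in N$. Then $|s|\lesssim|\g|$, and a stable letter conjugates $s$ to an element of $B$ of length $|s|$.
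\end{proof}

The main estimate is the following. It occupies Section~\ref{secCL}.

\begin{prop}\label{propCL}
$H$ has linear conjugator length.
\end{prop}

We can now complete the proof of Theorem~\ref{main}. Part (1) follows from Lemma~\ref{fp}, Proposition~\ref{propCL} and Theorem~\ref{BC}. The group $G$ is isometrically embedded in $H$ for the lengths we have defined, which gives the last sentence of the theorem.

For (2), let $1\ne g\in G$. Then $(1,g)$ is not conjugate in $V$ to any $(d,1)$ or $(d,\pi(d))$. By Proposition~\ref{propB}(2), it is not conjugate in $V$ into $1\times N$ either. So by Lemma~\ref{trees}(4), any element of $G$ that is conjugate to $g$ in $H$ is conjugate to it in $V$. It is then conjugate to $g$ in $B$, so in $G*N$, and so in $G$.

For (3), membership in $N$ and in $F$ is decidable in $\G$. So we can solve the word problem of $M$ and decide membership in each $\G_i$, $N_i$ and $R$. To decide whether $m\in D$, first decide whether $\lambda(m)$ lies in the undistorted subgroup $A*A$. If it does, find $q\in D$ with $\lambda(q)=\lambda(m)$, and test whether $q^{-1}m\in R$.

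Given an oracle for conjugacy in $G$, Proposition~\ref{propB}(3) solves the word problem of $B$ and membership in $N\le B$. We can then decide membership in the edge groups of $V$, and so solve the word problem of $H$. Thus the word problem of $H$ reduces to the conjugacy problem of $G$. That reduces to the conjugacy problem of $H$ by (2), which in turn reduces to the word problem of $H$ by (1). Apart from the three deferred propositions, Theorem~\ref{main} is proved.

\section{The group $Q$}\label{secQ}

\begin{proof}[Proof of Proposition~\ref{propQ}]
We take two doubles. The first turns all recursive presentations into a single group with solvable word problem. The second tames the cyclic subgroups.

List the Turing machines that enumerate words over $X^{\pm1}$. For $m,i\ge0$, let $r_{m,i}$ be the word output by machine $m$ at step $i$, or the empty word if there is none. In $\Phi=\FF(X,\mathtt y,\mathtt z)$, let
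$$U=\langle\,\mathtt z^m\mathtt y^i\,r_{m,i}\,\mathtt y^{-i}\mathtt z^{-m} : m,i\ge0\,\rangle.$$
The normal closure of $X$ is the free product of the subgroups $w\FF(X)w^{-1}$ for $w\in\FF(\mathtt y,\mathtt z)$. The subgroup $U$ is a free product of computable cyclic subgroups of these factors. So membership in $U$ is decidable, and $\Lambda=\Phi*_U\Phi$ has solvable word problem.

By Theorem~\ref{bors}, $\Lambda$ is undistorted in a finitely presented group $Q_0$ with solvable word problem. Choose a generating set $Y_0$ of $Q_0$ that includes the generators of $\Lambda$. Let $\G_0$ and $N_0$ come from applying Lemma~\ref{rips} to $Q_0$, and put
$$Q=\G_0*_{N_0}\G_0.$$
This group is torsion-free and finitely presented, and it has solvable word problem. Let $Y$ consist of two copies of $Y_0$ and the generators of $N_0$.

For $x\in Q$, let $x^\flat\in\G_0$ be its image under the fold, and let $x^\sharp\in Q_0*Q_0$ be its image modulo $N_0$. Lift $x^\sharp$ to a word of the same length. This word differs from $x$ by an element of $N_0$, which equals its own fold. Therefore
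\begin{equation}\label{twocoords}
|x|\lesssim|x^\flat|+|x^\sharp|\lesssim|x|.
\end{equation}

\emph{Proof of (1).} If $x$ is loxodromic, then so is $x^\sharp$. The normal form of $(x^\sharp)^{j+1}$ is then obtained from that of $(x^\sharp)^j$, for $j\ge1$, by inserting a period. So $|(x^\sharp)^j|$ is strictly increasing. Lemma~\ref{axis}, applied to $x^\flat$, and \eqref{twocoords} give both bounds.

If $x$ is elliptic, then $x=cx_0c^{-1}$, where $x_0\ne1$ lies in a factor and $|c|\lesssim|x|$. The factors are retracts of $Q$. So Lemma~\ref{axis} gives
$$|x^j|\lesssim|x|+|x_0^j|\lesssim|x|+|x_0^k|\lesssim|x|+|x^k|.$$
Also $x^\flat\ne1$, so $k\lesssim|(x^\flat)^k|\le|x^k|$.

\emph{Proof of (2).} Let machine $m$ enumerate relators for $B$. Put $\Phi_m=\mathtt z^m\FF(X,\mathtt y)\mathtt z^{-m}$, which is a free factor of $\Phi$. The subgroup $U_m=U\cap\Phi_m$ is generated by the listed generators of $U$ that have first index $m$. Let $\theta_m:\Phi_m\to\FF(X)$ kill $\mathtt y$ and $\mathtt z$. Then $\theta_m(U_m)$ is generated by the relators of $B$.

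We claim that $A_0=\Phi_m*_{U_m}\Phi_m$ is undistorted in $\Lambda$. The kernel $Z$ of the $\mathtt z$-exponent on $\Phi$ is the free product of the subgroups $\Phi_j$ for $j\in\Z$. The projection $Z\to\Phi_m$ maps $U$ onto $U_m$, and so induces a retraction $Z*_UZ\to A_0$. It maps a word of length $n$ in the generators of $\Phi$ to one of length at most $n$ in the basis of $\Phi_m$.

Now take a reduced path of least weight for an element of $A_0$. Its syllables lie in $U\Phi_mU\subseteq Z$, by the normal form theorem. Applying the retraction to each syllable proves the claim.

Let $F_0=\Phi_m*\Phi_m$, a free factor of $\FF(Y_0)$. Define $\theta_0$ on $F_0$ to be $\theta_m$ on the first factor and trivial on the second. The kernel $R_0$ of $F_0\to A_0\le Q_0$ is normally generated by the relators that identify the two copies of $U_m$. So $\theta_0(R_0)$ normally generates $\ker(\FF(X)\to B)$.

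Repeat this step. Let $F=F_0*F_0$, a free factor of $\FF(Y)$, and let $\theta$ be $\theta_0$ on the first factor and trivial on the second. Since $F_0\cap N_0=R_0$ in $\G_0$, the image of $F$ in $Q$ is $A=F_0*_{R_0}F_0$. So $\theta(R)$ has the same normal closure as $\theta_0(R_0)$.

Finally, let $x\in A$. Then $x^\sharp$ lies in the undistorted subgroup $A_0*A_0$ of $Q_0*Q_0$. So $x=qr$, where $q$ is a word of length $\lesssim|x|$ in the generators of $A$, and $r\in R_0$. The element $r$ has length $\lesssim|x|$ in the retract $\G_0$, and so also in the quasiconvex subgroup $F_0$. Thus $A$ is undistorted.
\end{proof}

\section{The group $B$}\label{secB}

We use the notation of Section~\ref{defB}, with $P$ arbitrary.

\begin{lemma}\label{E}
If $ex=x'e'$, with $e,e'\in E$ and $x\in L\smallsetminus E$, then $|e|\le2(|x|+|x'|)$. In particular, $E$ is malnormal in $L$. An element of $L$ that is conjugate into $E$ is conjugate to a small element of $E$.
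\end{lemma}

\begin{proof}
A \emph{block} is a word $(\mathtt c_i\sigma\mathtt c_{i+1})^{\pm1}$, with $1\le i\le4$ and $\sigma$ a word in $\mathtt a,\mathtt b$. In the reduced word for an element of $E$, a block can occur only in its evident position within a factor $W_\sigma^{\pm1}$. So in the Cayley tree of $L$, if the geodesics $[1,e]$ and $x'[1,e']$ shared a block, then they would share the vertex at which that copy of $W_\sigma$ begins, in the sense that this vertex would lie in both $E$ and $x'E$. This is impossible, as $x'\notin E$.

A subword of $e$ that contains no block meets at most two consecutive factors $W_\sigma^{\pm1}$ and $W_\tau^{\pm1}$. If it meets two, then its length is at most $2|\sigma|+2|\tau|+2$, whereas $|e|\ge4|\sigma|+4|\tau|+10$. If it meets one, then its length is at most $2|\sigma|+1$, whereas $|e|\ge4|\sigma|+5$. So the overlap of the two geodesics has length at most $|e|/2$. It also has length at least $|e|-|x|-|x'|$, and the inequality follows.

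Applying the inequality to the powers of an element of $E\cap xEx^{-1}$ shows that this element is trivial. Finally, a cyclically reduced product of the $W_\sigma^{\pm1}$ loses at most a third of its length under cyclic reduction in $L$. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}]
(1) We have $\nu(\sigma)=W_\sigma^{-1}W'_\sigma$, a word of length $\lesssim|\sigma|$. By the definition of a naming, every syllable has word length $\lesssim$ its length. The reverse comparison is clear. The relators of $B$ are the commutators $[W_\tau,W_\sigma^{-1}W'_\sigma]$ and the relators among the $\nu(\sigma)$.

(2) A non-trivial element $(1,x)$ is not conjugate in $E\times P$ into either edge group. So it fixes only one vertex of the Bass--Serre tree.

(3) Record a syllable $(e,x)$ as the reduced word $e$ together with a word in the names for $x$. Its size is the larger of $|e|$ and the total length of those names. To recognize pinches, we must test whether a word in $L$ lies in $E$, which we do by reading off the names from its blocks. We must also test whether $x=1$ or $x=\nu(e)$. Removing a pinch does not increase the total size of the syllables.

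(4) Suppose the two elements are loxodromic. Each edge of a cyclically reduced path adjoins a syllable in $L\smallsetminus E$ or in its primed copy. So Lemma~\ref{E} shows that the $p_j$ in \eqref{collins} are small.

Suppose instead that they are elliptic. We may assume they lie in vertex groups. The free group $L$ has linear conjugator length, and so does $E$, by malnormality. This deals with elements that are conjugate in a vertex group.

Otherwise there is a chain between them. Each is then conjugate in its vertex group to a small element of an edge group. In $L$ and $L'$ this is Lemma~\ref{E}. In $E\times P$, if $(e,x)$ is conjugate into an edge group, then it is conjugate to $(e,1)$ or to $(e,\nu(e))$. So we may assume that both elements lie in edge groups.

By malnormality, the $E$-coordinates along the chain are all conjugate in $E$. If the two elements lie in the same edge group, then a small element of it conjugates one to the other. If not, then at some step $(e_1,1)$ is conjugate in $E\times P$ to $(e_2,\nu(e_2))$. Then $\nu$ vanishes on this conjugacy class of $E$, so the two elements lie in both edge groups after all.
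\end{proof}

\section{Computation of $\CL_H$}\label{secCL}

We return to the notation of Section~\ref{construction}, and we prove Proposition~\ref{propCL} by working up from $\G$ to $M$ to $H$. Lemmas~\ref{gamma} and \ref{system} give small solutions to certain equations in $\G$. Lemma~\ref{malnormal} shows that $D$ is malnormal in $M$ modulo $R$, with a linear bound. This will reduce the equations \eqref{collins} in $H$ to a system in a single unknown from $N$.

\subsection{Equations in $\G$}

\begin{lemma}\label{gamma}
The following hold in $\G$.
\begin{enumerate}
\item Conjugate elements have a small conjugator.
\item If an element of $N$ conjugates $u$ to $v$, then a small element of $N$ does.
\item If $f\g=\g'f'$, with $f,f'\in F$ and $\g\notin F$, then $|f|\lesssim|\g|+|\g'|$.
\item If $\bar\g\in A$, then $\bar\g=\bar f$ for some small $f\in F$.
\item If $u$ is conjugate into $F$, then a small element conjugates it into $F$.
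\end{enumerate}
\end{lemma}

\begin{proof}
Part (4) holds because $A$ is undistorted.

For each of the other parts, it suffices to find a solution that has small $\rho$ and whose word length is bounded by a fixed polynomial in the word lengths of the data. Indeed, consider the function that takes words for the data, searches all words up to this bound, and returns the first solution with least $\rho$. It is primitive recursive relative to the word problem of $Q$, so it is one of the $\phi_i$. Applying it to cheapest scripts for the data gives a solution with both $\kappa$ and $\rho$ small. In (3), the solution is unique by malnormality.

We use repeatedly that a vertex $x$ within a bounded distance of a geodesic $[1,u]$ has $\rho(x)\lesssim\rho(u)$. We may assume $u\ne1$.

(1) A conjugator from $u$ to $v$ carries the axis of $u$ to within a bounded Hausdorff distance of the axis of $v$. By Lemma~\ref{axis}, the geodesics $[1,u]$ and $[1,v]$ pass close to a whole period of their axes. After multiplying by a power of $v$, the conjugator therefore has the form $g=x'zx^{-1}$, where $x\in[1,u]$, $x'\in[1,v]$, and $z$ has bounded word length. This $g$ is as required.

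(5) If $u\in gFg^{-1}$, then the axis of $u$ lies within a bounded distance of $gF$, by quasiconvexity. So $gF$ contains a vertex within a bounded distance of $[1,u]$. The inverse of this vertex conjugates $u$ into $F$.

(2) Take $g$ as in (1), and let $w$ generate the centralizer of $u$, with $u=w^m$ and $m\ge1$. Some $gw^k$ lies in $N$. If $\bar w=1$, then $g\in N$ and we are done. Otherwise $\bar w^k=\bar g^{-1}$, so $|k|\lesssim|\bar g|$ by Proposition~\ref{propQ}(1). Hence $gw^k$ has at most quadratic word length.

Write $w=yw_0y^{-1}$ as in Lemma~\ref{axis}. The path labelled $yw_0^my^{-1}$ stays near $[1,u]$. So the paths labelled $y$ and $w_0$ have images in $Q$ of diameter $\lesssim\rho(u)$. In particular, $\bar w_0$ and $\bar w_0^k=\bar y^{-1}\bar g^{-1}\bar y$ are small in $Q$. By Proposition~\ref{propQ}(1), so is $\bar w_0^j$ for every $j$ between $0$ and $k$. Thus the path labelled $yw_0^ky^{-1}$ has an image of small diameter. It is a uniform quasi-geodesic, so $\rho(w^k)$ and $\rho(gw^k)$ are small.

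(3) Each vertex of $[1,f]$ is within $2\delta$ of one of $[1,\g']$, $f[1,\g]$ and $\g'[1,f']$. Vertices of the third kind are within a bounded distance of both $F$ and $\g'F$. There are only boundedly many of these. For if $xz_1,x'z_1\in F$ and $xz_2,x'z_2\in\g'F$, then $x'x^{-1}\in F\cap\g'F\g'^{-1}=1$. So $[1,f]$ lies in a bounded neighbourhood of $[1,\g']\cup f[1,\g]$. Hence $f$ has linear word length, and $\rho(f)\lesssim\rho(\g)+\rho(\g')$.
\end{proof}

An \emph{$n$-system} in an unknown $s\in N$ is a finite set of conditions, each of one of the forms
$$\alpha_js\beta_j=1,\qquad\alpha_js\beta_j\in N,\qquad\alpha_js\beta_j\in F,$$
where $\alpha_j,\beta_j\in\G$ have length at most $n$. There is no bound on the number of conditions. A subset of $N\times N$ is an \emph{$n$-simple relation} if it consists of the pairs $(s,\alpha s\beta)$ as $s$ ranges over the solutions of an $n$-system, where $|\alpha|,|\beta|\le n$.

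A single pair of elements of length at most $n$ is a $2n$-simple relation. By substitution, the composite of an $n$-simple relation and an $n'$-simple relation is $(n+n')$-simple.

\begin{lemma}\label{system}
If an $n$-simple relation contains a pair $(s,s)$, then it contains such a pair with $|s|\lesssim n$.
\end{lemma}

\begin{proof}
We must solve an $n$-system together with an equation $\alpha s\beta=s$, given one solution. A condition $\alpha_js\beta_j=1$ forces $s$ to be small. A condition $\alpha_js\beta_j\in N$ holds for all $s\in N$, since it holds for one. If there are no other conditions, then Lemma~\ref{gamma}(2) applies.

Suppose our solution satisfies $\alpha_1s\beta_1=f\in F$ and $\alpha_2s\beta_2=f'\in F$. Then
$$f\,(\beta_1^{-1}\beta_2)=(\alpha_1\alpha_2^{-1})\,f'.$$
If $\beta_1^{-1}\beta_2\notin F$, then $f$ is small by Lemma~\ref{gamma}(3), and so $s$ is small. Otherwise $\alpha_1\alpha_2^{-1}\in F$ too, and the two conditions are equivalent.

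We are left with a single condition $\alpha_1s\beta_1\in F$. By Lemma~\ref{gamma}(4), its solutions in $N$ are the elements $\alpha_1^{-1}f_0r\beta_1^{-1}$ with $r\in R$, for some small $f_0\in F$. The equation $\alpha s\beta=s$ becomes $rv=ur$, for certain small $u$ and $v$.

If $v\notin F$, then $r$ is small by Lemma~\ref{gamma}(3). If $v=1$, then we can take $r=1$. If $1\ne v\in F$, then $u\in F$, and Lemma~\ref{gamma}(2) gives a small solution $r\in N$. By malnormality it lies in $F\cap N=R$.
\end{proof}

Let $S$ and $S'$ be subgroups of a group with a length, each identified with $N$ or with $R$. We call $(S,S')$ a \emph{simple pair} if it has the following property. Whenever $sb=b's'$ with $s\in S$ and $s'\in S'$, the pair $(s,s')$ belongs to an $n$-simple relation, with $n\lesssim|b|+|b'|$, all of whose members lie in $S\times S'$ and satisfy the same equation.

\subsection{Conjugacy in $M$}

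\begin{lemma}\label{simpleM}
If $S,S'\in\{N_1,N_2,R\}$, then $(S,S')$ is a simple pair in $M$.
\end{lemma}

\begin{proof}
Suppose $sb=b's'$. Write $b$ and $b'$ as reduced paths of least weight, from a vertex whose group contains $S$ to one whose group contains $S'$. They have the same edges. Let their syllables be $a_0,\dots,a_k$ and $a'_0,\dots,a'_k$, regarded as elements of $\G$.

By the normal form theorem, the equation holds if and only if
$$(a'_0\cdots a'_{j-1})^{-1}\,s\,(a_0\cdots a_{j-1})$$
lies in the $j$-th edge group for $1\le j\le k$, and equals $s'$ for $j=k+1$. Each edge group is $N$ or $F$. Together with the conditions $s\in S$ and $s'\in S'$, this defines a $(|b|+|b'|)$-simple relation.
\end{proof}

Let $T$ be the Bass--Serre tree of $M$, and let $o_i$ be the vertex with stabilizer $\G_i$. The translates of $o_i$ are the vertices of \emph{type $i$}. Let $T_D=D\cdot[o_1,o_4]$. This is a subtree, on which $R$ acts trivially.

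Applying $\lambda$ shows that the stabilizers of $o_1,o_2,o_3,o_4$ in $D$ are $F_1,R,R,F_4$. So a vertex of type $2$ or $3$ in $T_D$ has exactly two edges in $T_D$. We call this pair of edges a \emph{corner} of $T_D$. The stabilizer in $M$ of the corner at $o_2$ or $o_3$ is $N\cap F=R$, and $D$ is transitive on the corners of each type. Therefore
\begin{equation}\label{corner}
\text{if $T_D$ and $mT_D$ share a corner, then $m\in D$.}
\end{equation}
We also have:
\begin{equation}\label{short}
\text{if $mo_i\in T_D$, then $mo_i=do_i$ for some $d\in D$ with $|d|\lesssim|m|$.}
\end{equation}
To see this, write $mo_i=do_i$ with $d\in D$, so that $d\in m\G_i$. If $i=2$ or $3$, then $\lambda(d)=\lambda(m)$. If $i=1$ or $4$, multiply $d$ by an element of $F_i$ so that $\lambda(d)$ does not end in the corresponding free factor; then $|\lambda(d)|\le|\lambda(m)|$. Now apply \eqref{lift}.

\begin{lemma}\label{malnormal}
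Suppose $dm=m'd'$, with $d,d'\in D$ and $m\in M\smallsetminus D$. Then $|\lambda(d)|,|\lambda(d')|\lesssim|m|+|m'|$. In particular, $D\cap mDm^{-1}\le R$.
\end{lemma}

\begin{proof}
It suffices to bound $\lambda(d)$. Let $\Pi$ be $T_D\cap mT_D$ if this is non-empty, and otherwise the vertex of $T_D$ nearest to $mT_D$. Define $\Pi'$ from $m'$ in the same way. Then $d\Pi=\Pi'$.

The geodesic $[o_1,mo_1]$ meets $\Pi$. By Lemma~\ref{trees}(1) and \eqref{short}, $\Pi$ contains a vertex $d_1o_i$ with $d_1\in D$ small. By \eqref{corner}, $\Pi$ contains no corner. So either $\Pi\subseteq d_1[o_2,o_3]$, or $\Pi$ contains exactly one vertex of type $1$ or $4$, which is $d_1o_1$ or $d_1o_4$.

The same holds for $\Pi'$, with some small $d'_1\in D$. Replace $m$, $m'$ and $d$ by $d_1^{-1}m$, $d_1'^{-1}m'$ and $d_1'^{-1}dd_1$. We may thus assume $d_1=d'_1=1$.

In the first case, $d$ fixes $[o_2,o_3]$, so $\lambda(d)=1$. In the second case we may assume by symmetry that $o_1\in\Pi$. Then $d$ fixes $o_1$, so $d=f_1$ for some $f\in F$. There are two subcases.

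\emph{Subcase: $o_1\in mT_D$.} Apply \eqref{short} to $m^{-1}o_1$. This gives a small $\g\in mD\cap\G_1$, and $\g\notin F_1$. Likewise there is a small $\g'\in m'D\cap\G_1$. Then $\g'^{-1}f_1\g\in D\cap\G_1=F_1$, so $f$ is small by Lemma~\ref{gamma}(3).

\emph{Subcase: $o_1\notin mT_D$.} Then $f_1$ carries the first edge of $[o_1,mo_1]$ to the first edge of $[o_1,m'o_1]$, as these edges lead towards $mT_D$ and $m'T_D$. They are cosets $\g N_1$ and $\g'N_1$, where $\g$ and $\g'$ are the first syllables of paths for $m$ and $m'$. So $\bar f=\bar\g'\bar\g^{-1}$ is small.

For the last claim, let $d\in D\cap mDm^{-1}$. The estimate bounds $|\lambda(d)^k|$ independently of $k$. Since $Q*Q$ is torsion-free, $\lambda(d)=1$.
\end{proof}

\begin{lemma}\label{CLM}
$M$ and $D$ have linear conjugator length. If an element of $M$ is conjugate into $N_1$, $N_2$ or $D$, then a small element conjugates it into that subgroup.
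\end{lemma}

\begin{proof}
We start with an observation. Suppose $u\in\G_i$ also fixes a vertex of type $j$. Then $u$ is conjugate into each edge group between $\G_i$ and $\G_j$, and so its fold is conjugate in $\G$ into $N$ or $F$ accordingly. Now $N$ is normal, and Lemma~\ref{gamma}(5) deals with $F$. So a small element conjugates $u$ into $\G_j$.

Conjugate elements of $M$ have conjugate folds. So this observation and Lemma~\ref{gamma}(1) give small conjugators between conjugate elliptic elements. The observation also proves the claim about $N_1$ and $N_2$. With Lemma~\ref{gamma}(5), it proves the claim about $D$ for elliptic elements, since each elliptic element of $D$ is conjugate into $F_1$ or $F_4$.

For conjugate loxodromic elements, consider \eqref{collins}. If the paths use only the edge with group $F$, then every syllable lies outside $F$, and Lemma~\ref{gamma}(3) shows that $p_1$ is small. Otherwise we may assume that $p_1=s$ lies in $N_1$ or $N_2$. In $\G$ we have
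$$p_j=(a'_1\cdots a'_{j-1})^{-1}\,s\,(a_1\cdots a_{j-1}).$$
We need each $p_j$ to lie in its edge group, and we need $p_{k+1}=s$. Lemma~\ref{system} gives a small solution. So $M$ has linear conjugator length.

Next suppose $u$ is loxodromic and $c^{-1}uc\in D$. The axis of $u$ in $T$ lies in $cT_D$, so it passes through corners of $cT_D$ of type $2$. By Lemma~\ref{trees}(2), one of these consists of edges $gN_1$ and $g\g F_2$, where $g\in M$ and $\g\in\G_2$ are small. It is a translate of the corner at $o_2$, so $\bar\g\in A$. Take a small $f\in F$ with $\bar f=\bar\g$. The small element $c_0=g\g f_2^{-1}$ carries the corner at $o_2$ to this corner. By \eqref{corner}, $c_0D=cD$, and so $c_0^{-1}uc_0\in D$.

Finally, suppose $d$ and $d'$ are conjugate in $D$. If $d\notin R$, take a small conjugator in $M$. It lies in $D$ by Lemma~\ref{malnormal}. If $1\ne d\in R$, then $d'\in R$, and their folds are conjugate. Take a small conjugator in $\G_1$. It lies in $F_1$ by malnormality.
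\end{proof}

\subsection{Conjugacy in $V$}
Since $\pi(R)=1$, both $D$-edges identify $R$ with $R\times1\le V$.

\begin{lemma}\label{CLV}
$V$ has linear conjugator length. If an element of $V$ is conjugate in $V$ into an edge group, then a small element of $V$ conjugates it into that edge group. If $S,S'\in\{R\times1,1\times N\}$, then $(S,S')$ is a simple pair in $V$.
\end{lemma}

\begin{proof}
The groups $G$ and $N$ have linear conjugator length, by construction and by Lemma~\ref{gamma}(2) respectively. Hence so do $P=G*N$ and, by Proposition~\ref{propB}(4), $B$. With Lemma~\ref{CLM}, this gives the first claim.

For the second claim it suffices to find a small conjugate in the edge group. If $(d,g)$ is conjugate into a $D$-edge group, then it is conjugate to $(d,1)$ or to $(d,\pi(d))$, as appropriate.

If $(d,g)\ne1$ is conjugate into $1\times N$, then $d=1$ and $g$ is elliptic in $B$. Conjugate $g$ by a small element into a vertex group of $B$. Non-trivial elements of $P$ fix only one vertex, so the result lies in $P$, and it is conjugate in $P$ into $N$. Cyclic reduction in $G*N$ now gives a small conjugate in $N$.

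For the third claim, let $b=(d,g)$ and $b'=(d',g')$, and suppose $sb=b's'$.

\emph{Case: $S=S'=R\times1$.} Then $g=g'$ and $\lambda(d)=\lambda(d')$. So every $s\in R$ gives a solution. The corresponding $s'$ is $\alpha s\beta$, where $\alpha$ and $\beta$ are the folds of $d'^{-1}$ and $d$. This is a simple relation.

\emph{Case: $S\ne S'$.} The two coordinates of the equation determine $s$ and $s'$, and show that both are small.

\emph{Case: $S=S'=1\times N$.} Then $d=d'$ and $sg=g's'$ in $B$. Suppose $g\notin E\times P$. Reduced paths for $g$ and $g'$ begin with syllables $a_0,a'_0\in E\times P$, followed by syllables $a_1,a'_1$ in $L$ or $L'$ that lie outside the edge group. There are edge group elements $p_1,p_2$ with $sa_0=a'_0p_1$ and $p_1a_1=a'_1p_2$. By Lemma~\ref{E}, $p_1$ is small, and so $s$ and $s'$ are small.

Otherwise $g=(e,x)$ and $g'=(e,x')$, with $sx=x's'$ in $G*N$. If $x\notin N$, then comparing first syllables shows that $s$ and $s'$ are small. If $x\in N$, then $x'\in N$, and the solutions form the simple relation $\{(s,x'^{-1}sx):s\in N\}$.
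\end{proof}

\subsection{Conjugacy in $H$}

\begin{proof}[Proof of Proposition~\ref{propCL}]
Let $u$ and $v$ be conjugate non-trivial elements of $H$, and let $n=|u|+|v|$.

\emph{Case: $u$ and $v$ are loxodromic.} By Lemma~\ref{trees}, we may assume they are cyclically reduced paths with
$$k+\sum_j(|a_j|+|a'_j|)\lesssim n,$$
and that \eqref{collins} has a solution $(p_j)$. We seek a solution with $p_1$ small. Put $n_j=|a_j|+|a'_j|+1$.

If $\ep_j$ is an $N$-edge, put $S_j=N$ and $q_j=1$. If $\ep_j$ is a $D$-edge, put $S_j=R$. In that case one of the two syllables adjoining $\ep_j$ lies in $M$ or $M'$. Call it $a_i$, where $i\in\{j-1,j\}$. We claim that $|\lambda(p_j)|\lesssim n_i$.

If the other edge adjoining $a_i$ is an $N$-edge, the claim follows by applying $\lambda$ to the $i$-th equation. If it is a $D$-edge, then the path backtracks at $a_i$. So $a_i\notin D$, and the claim is Lemma~\ref{malnormal}. By \eqref{lift}, we can choose $q_j\in D$ with $p_j\in q_jR$ and $|q_j|\lesssim n_i$.

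Now $\sum|q_j|\lesssim n$. Substituting $p_j=q_js_j$ turns \eqref{collins} into
$$s_j\,a_j=(q_j^{-1}a'_jq_{j+1})\,s_{j+1},\qquad s_j\in S_j.$$
By Lemmas~\ref{simpleM} and \ref{CLV}, the pair $(s_j,s_{j+1})$ belongs to an $m_j$-simple relation consisting of solutions of the $j$-th equation, where $m_j\lesssim n_j+|q_j|+|q_{j+1}|$. The edge maps respect our identifications of the $S_j$ with subgroups of $N$, so we can compose these $k$ relations.

The composite is $(\sum m_j)$-simple, with $\sum m_j\lesssim n$, and it contains $(s_1,s_1)$. By Lemma~\ref{system} it contains a pair $(s,s)$ with $|s|\lesssim n$. So \eqref{collins} has a solution with $p_1=q_1s$, which is small.

\emph{Case: $u$ and $v$ are elliptic.} We may assume they lie in vertex groups. If they are conjugate in a vertex group, then Lemma~\ref{CLM} or \ref{CLV} applies. Otherwise there is a chain between them, and by the same lemmas we may assume that $u$ and $v$ lie in edge groups.

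Call an element of an edge group \emph{singular} if it belongs to an $N$-edge group or to the subgroup $R$ of a $D$-edge group. It then has a \emph{value} in $N$. We claim that if one term of the chain is singular, then so are its neighbours, and their values are conjugate in $\G$.

For a step in $M$ or $M'$, this holds because the singular elements are those killed by $\lambda$, and the value is the fold. For a step in $V$, an edge group element conjugate to $(r,1)$, with $r\in R$, has the form $(r',1)$, with $r'$ conjugate to $r$ in $D$. An edge group element conjugate to $(1,s)$, with $1\ne s\in N$, has the form $(1,s')$. Here $s'$ is conjugate to $s$ in $N$, by Proposition~\ref{propB}(2). This proves the claim.

\emph{Subcase: the chain is singular.} A product of at most two stable letters or their inverses conjugates any singular element to the element of $N_1\le\G_1$ that has the same value. So Lemma~\ref{gamma}(1) gives a small conjugator from $u$ to $v$.

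\emph{Subcase: the chain is not singular.} Each term then lies in a $D$-edge group, and corresponds to an element of $D\smallsetminus R$. These elements are all conjugate in $D$. For a step in $M$ or $M'$ this is Lemma~\ref{malnormal}, and for a step in $V$ it follows by taking first coordinates.

If $u$ and $v$ lie in the same edge group, then Lemma~\ref{CLM} gives a small conjugator in that group. If not, then at some step $(d_1,1)$ is conjugate in $V$ to $(d_2,\pi(d_2))$. Then $\pi$ vanishes on this conjugacy class of $D$. So $u$ and $v$ lie in both $D$-edge groups, and the same argument applies.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Proof of Theorem~\ref{negative}}\label{secneg}

We may assume that $f$ is non-decreasing. For $i\ge1$, let $u_i,v_i,w_i,z_i$ be the words $W_\sigma^{-1}W'_\sigma$ over $X^{\pm1}$ with $\sigma=\mathtt a^i\mathtt b,\ \mathtt a^i\mathtt b^2,\ \mathtt a^i\mathtt b^3,\ \mathtt a^i\mathtt b^4$ respectively. They have length $\lesssim i$.

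\subsection{A set that defeats all short certificates}
A \emph{test} consists of a finite presentation, a word in its generators for each letter of $X$, and an integer $C\ge1$. Put $g(n)=Cf(Cn+C)+Cn+C$. The test \emph{accepts} $i$ if there is a word $t$ of length at most $g(i)$ such that
$$tu_it^{-1}v_i^{-1}\qquad\text{and}\qquad tw_it^{-1}z_i^{-1}$$
are both trivial, with area at most $g(g(i))$, in this presentation. Whether a given test accepts $i$ is decidable.

List the tests effectively. Let $I$ be the set of integers $2j+1$ such that the $j$-th test does not accept $2j+1$. Then $I$ is a recursive set of odd numbers, and no test accepts exactly the elements of $I$. Fix a machine that decides $I$, and let $\tau_i$ be its running time on input $i$, plus $i^2+5$.

\subsection{The group}
Let $q_i=2\tau_i+1$, and let $p_i$ be the least prime greater than $q_i^5$. Let
$$K_i=(\Z/p_i)\rtimes(\Z/p_i)^\times$$
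be the affine group, in which all non-trivial translations are conjugate. Put $P=\bigoplus_iK_i$.

We give five names to elements of $K_i$. The names $\mathtt a^i\mathtt b$, $\mathtt a^i\mathtt b^2$ and $\mathtt a^i\mathtt b^3$ denote the translations by $1$, $q_i$ and $q_i^2$. The name $\mathtt a^i\mathtt b^4$ denotes the translation by $q_i^3$ if $i\in I$, and by $q_i^4$ if $i\notin I$. The name $\mathtt a^i\mathtt b^{\tau_i}$ denotes multiplication by the least primitive root.

Define the length of $x\in P$ to be the least total length of the names in an expression for $x$. We then have a naming. Let $G=B(P)$. In $G$, the words $u_i,v_i,w_i,z_i$ represent the four named translations.

The set of names is decidable in polynomial time, since we can test whether $\tau_i\le n$ by running the machine for $n$ steps. We claim that the conjugacy problem of $P$, for words in the names of total length $n$, is also solvable in polynomial time. We treat each coordinate $i$ separately.

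If $\tau_i\le n$, then $K_i$ has order polynomial in $n$, and we construct it explicitly. If $\tau_i>n$, then the fifth name does not occur. The $i$-th coordinate is then a combination of the four named translations, with coefficients of absolute value less than $\tau_i$. By uniqueness of expansions in base $q_i$, it is trivial exactly when all the coefficients vanish. Two such elements are conjugate exactly when both are trivial or neither is. This proves the claim.

By Proposition~\ref{propB}(3), the word problem of $G$ is in $\mathrm{P}$. By Proposition~\ref{propB}(4), a conjugacy in $G$ is certified by boundedly many moves of linear size, and each move can be checked in polynomial time. So the conjugacy problem of $G$ is in $\mathrm{NP}$.

\subsection{The obstruction}
Let $H$ be any group containing $G$. The elements $u_i$ and $v_i$ are conjugate, and $w_i=u_i^{q_i^2}$. So every $t\in H$ with $tu_it^{-1}=v_i$ satisfies
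\begin{equation}\label{forced}
tw_it^{-1}=v_i^{q_i^2}.
\end{equation}
The right-hand side is the translation by $q_i^3$. It equals $z_i$ if and only if $i\in I$.

For (1), suppose $H$ is finitely presented and $\Ann_H\preceq f$. By Theorem~\ref{BC}, $\CL_H\preceq f$ and $\Area_H\preceq f$. Form a test from a presentation of $H$, the embedding of $G$, and a large constant $C$. If $i\in I$, then a shortest conjugator from $u_i$ to $v_i$ shows that the test accepts $i$. If $i\notin I$, then by \eqref{forced} no $t$ satisfies both equations. So the test accepts exactly the elements of $I$, a contradiction.

For (2), suppose $H$ is finitely generated and has linear conjugator length. By \eqref{forced}, the translation by $q_i^3$ has word length $\lesssim i$ in $H$. Now let $i$ be even, so that $i\notin I$. This translation is not a combination of the translations by $1$, $q_i$, $q_i^2$ and $q_i^4$ with coefficients of absolute value less than $\tau_i$. So its length in $P$ is at least $\tau_i\ge i^2$.

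By Lemma~\ref{trees}(1) and Proposition~\ref{propB}(1), its word length in $G$ is therefore at least a constant multiple of $i^2$. So $G$ is distorted in $H$. \qed

\begin{thebibliography}{BORS}

\bibitem[BORS]{BORS} J.-C. Birget, A.~Yu. Ol'shanskii, E. Rips and M.~V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, \emph{Ann. of Math.} 156 (2002), 467--518.

\bibitem[BC]{BC} S.~G. Brick and J.~M. Corson, Annular Dehn functions of groups, \emph{Bull. Austral. Math. Soc.} 58 (1998), 453--464.

\bibitem[Bri]{Bri} M.~R. Bridson, Conjugacy in fibre products, distortion, and the geometry of cyclic subgroups, arXiv:2507.17598.

\bibitem[BH]{BH} M.~R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BRS]{BRS} M.~R. Bridson, T.~R. Riley and A.~W. Sale, Conjugator length in finitely presented groups, arXiv:2607.20401.

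\bibitem[Cla]{Cla} C.~R.~J. Clapham, An embedding theorem for finitely generated groups, \emph{Proc. London Math. Soc.} (3) 17 (1967), 419--430.

\bibitem[CM]{CM} D.~J. Collins and C.~F. Miller III, The conjugacy problem and subgroups of finite index, \emph{Proc. London Math. Soc.} (3) 34 (1977), 535--556.

\bibitem[Dar]{Dar} A. Darbinyan, Groups with decidable word problem that do not embed in groups with decidable conjugacy problem, arXiv:1708.09047.

\bibitem[GR]{GR} C. Gillis and T. Riley, Distinguishing filling invariants associated to conjugacy in groups, arXiv preprint, 2025.

\bibitem[GW1]{GW1} C. Gillis and F. Wagner, Conjugator length in finitely presented groups, arXiv:2601.08053.

\bibitem[GW2]{GW2} C. Gillis and F. Wagner, Conjugator lengths and isoperimetric functions, arXiv:2608.30879.

\bibitem[GMO]{GMO} G. Goffer, M. Mihaila and D. Osin, Conjugator length in finitely generated groups, arXiv:2609.11880.

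\bibitem[Hig]{Hig} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem[LS]{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Ol]{Ol} A.~Yu. Ol'shanskii, On the distortion of subgroups of finitely presented groups, \emph{Mat. Sb.} 188 (1997), no.~11, 51--98.

\bibitem[OS1]{OS1} A.~Yu. Ol'shanskii and M.~V. Sapir, The conjugacy problem and Higman embeddings, \emph{Mem. Amer. Math. Soc.} 170 (2004), no.~804.

\bibitem[OS2]{OS2} A.~Yu. Ol'shanskii and M.~V. Sapir, Subgroups of finitely presented groups with solvable conjugacy problem, arXiv:math/0405337.

\bibitem[Rips]{Rips} E. Rips, Subgroups of small cancellation groups, \emph{Bull. London Math. Soc.} 14 (1982), 45--47.

\bibitem[Sap]{Sap} M. Sapir, Asymptotic invariants, complexity of groups and related problems, arXiv:1012.1325.

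\bibitem[Ser]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Str]{Str} R. Strebel, Small cancellation groups, appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov} (\'E. Ghys and P. de la Harpe, eds.), Birkh\"auser, 1990.

\bibitem[Van]{Van} L. Vandeputte, The spectrum of conjugator length functions, arXiv:2609.09968.

\bibitem[Wag]{Wag} F. Wagner, Malnormal subgroups of finitely presented groups, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
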